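\documentclass{amsart}
\usepackage{amssymb,stmaryrd,enumerate,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\nn}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
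\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Critical geometric SPDEs and the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geometric stochastic heat equation on the two dimensional
torus, with values in a compact homogeneous space, is renormalised by the Ricci
flow. The result holds for the stationary lattice equation at logarithmically
weak coupling, on an interval of flow times of positive length.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the renormalisation of the system of SPDEs
\begin{equation}\label{eq:formal}
\partial_t u^i=\Delta u^i+\Gamma^i_{jk}(u)\nabla u^j\cdot\nabla u^k
+\sqrt{2/\beta}\,\sigma^i_j(u)\,\xi^j,\qquad x\in\T^2,\ t\geqslant0 .
\end{equation}
Here $u$ takes values in a Riemannian manifold $(M,g_0)$ with Christoffel
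symbols $\Gamma$, $\sigma\sigma^T=g_0^{-1}$, and $\xi$ is a space--time white
noise. Eq.~\eqref{eq:formal} is the Langevin dynamics of the nonlinear sigma
model. In two dimensions it is critical: all the terms of its formal expansion
have the same homogeneity, and no finite enhancement of the noise describes the
solution. The calculations of Polyakov~\cite{Pol} and Friedan~\cite{Fri} predict
that the geometry itself is renormalised. If the equation is regularised at
scale $\varepsilon$, then at scale $r$ the metric $g_0$ should be replaced by
$g(s)$, where
\begin{equation}\label{eq:ricci}
\partial_s g=-2\Ric(g),\qquad g(0)=g_0,\qquad
s=\frac{\log(r/\varepsilon)}{4\pi\beta}.
\end{equation}
To see the flow one has to control a range of scales which is exponentially
large in $\beta$, so an expansion in $1/\beta$ to any finite order is not
enough.

We prove the prediction for compact homogeneous targets. Let $G\subset O(D)$ be
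a compact connected group and let $M=Go$ be the orbit of a point $o\in\R^D$,
with the induced metric $g_0$ and the invariant probability measure $\nu$. Every
compact connected homogeneous Riemannian manifold is isometric to such an
orbit~\cite{Moo}. We regularise \eqref{eq:formal} on the lattice
$\T^2_\varepsilon=(\varepsilon\Z/\Z)^2$:
\begin{equation}\label{eq:spde}
\dd u_\varepsilon(t,x)=\pi_{u_\varepsilon(t,x)}\Delta_\varepsilon
u_\varepsilon(t,x)\,\dd t+\sqrt{2/\beta}\,\varepsilon^{-1}
\pi_{u_\varepsilon(t,x)}\circ\dd B_x(t),
\end{equation}
where $\pi_u$ is the orthogonal projection on $T_uM$, $\Delta_\varepsilon$ is
the lattice Laplacian and the $B_x$ are independent Brownian motions in $\R^D$.
The process is reversible for the measure
\begin{equation}\label{eq:gibbs}
\mu(\dd u)\propto e^{-\beta\mathscr H(u)}\prod_x\nu(\dd u_x),\qquad
\mathscr H(u)=\frac12\sum_{\text{edges }xy}|u_x-u_y|^2 .
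\end{equation}
For $f\in C^\infty(M)$ let $f_s$ solve the heat equation along the Ricci flow,
\[
\partial_sf_s=\Delta_{g(s)}f_s,\qquad f_0=f .
\]
For $z=(t,x)$ write $|z|=\max(|t|^{1/2},|x|)$. Our main result is the following.

\begin{theorem}\label{th:main}
There is $\tau_0>0$, depending only on $G$ and $o$, with the following property.
Fix $0<\tau\leqslant\tau_0$, let $\varepsilon\to0$ along the powers of $1/2$,
set $\beta=\log(1/\varepsilon)/(4\pi\tau)$ and let $u_\varepsilon$ be the
stationary solution of \eqref{eq:spde}.
\begin{enumerate}[1.]
\item For $f,h\in C^\infty(M)$, uniformly in
$z,z'\in[0,1]\times\T^2_\varepsilon$,
\[
\E[f(u_\varepsilon(z))h(u_\varepsilon(z'))]=\int_Mf_sh_s\,\dd\nu+o(1),\qquad
s=\frac{\log^+(|z-z'|/\varepsilon)}{4\pi\beta}.
\]
\item Let $X\in M$ have law $\nu$ and, given $X$, let $\varphi$ be the Gaussian
free field on $\T^2$ with values in $T_XM$ and covariance
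$(-\Delta)^{-1}\otimes g(\tau)^{-1}$. At any fixed time,
\[
\varepsilon^2\sum_xf(u_\varepsilon(x))\to f_\tau(X),\qquad
\sqrt\beta\,\varepsilon^2\sum_x\psi(x)f(u_\varepsilon(x))\to
\dd f_\tau(X)\,\varphi(\psi)
\]
in law, jointly for finitely many $f\in C^\infty(M)$ and trigonometric
polynomials $\psi$ with zero mean.
\end{enumerate}
\end{theorem}

For the unit sphere of $\R^D$, $D\geqslant3$, the first statement is Polyakov's
formula
\[
\E[u_\varepsilon(z)\cdot u_\varepsilon(z')]=\Big(1-\frac{D-2}{2\pi\beta}
\log^+\frac{|z-z'|}{\varepsilon}\Big)^{\frac{D-1}{D-2}}+o(1).
\]
When $g_0$ is not Einstein, as for a generic left invariant metric on $SU(2)$,
the flow changes the shape of the target and not only its size.

Theorem~\ref{th:main} does not cover the whole prediction. The time $\tau_0$ is
small and we do not reach the singular time of the flow. We do not treat
inhomogeneous targets, for which a divergent potential has to be removed. We
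also do not identify the evolution in time of the field $\varphi$.

\medskip

The method starts from the treatment of quasilinear equations on $\T^2$ by
Furlan and Gubinelli~\cite{FG}, itself inspired by Otto and Weber~\cite{OW}.
There a template problem is solved with frozen coefficients, and a nonlinear
paraproduct evaluates its solution at each frequency on the lower frequencies of
$u$. Space--time white noise is beyond the scope of that construction. We keep
its form, with three changes. The sum over frequencies becomes a product in the
group,
\begin{equation}\label{eq:ansatz}
u(x)=k\,r^{(n-1)}(x)\cdots r^{(0)}(x)\,o,
\end{equation}
where $r^{(j)}\in G$ lives at scale $\varepsilon L^j$ and depends on the coarser
factors through a parameter. The template problem is nonlinear, but it is a
contraction. Finally the template changes from one scale to the next. We prove
that its metric follows \eqref{eq:ricci} up to $O(\beta^{-1/2})$
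(Theorem~\ref{th:flow}) and that the law of \eqref{eq:ansatz} is within
$O(\varepsilon^3)$ of $\mu$ in total variation (Theorem~\ref{th:tv}).

The effective action is written as a function of the increments of a frame of
$u$, and is extended to increments which do not come from any frame. It is then
defined on a convex set, where its derivatives of order three and more contract
for dimensional reasons. No cluster expansion is needed.

\medskip

Three lines of earlier work are close to our result.
\begin{itemize}
\item For subcritical equations with solution dependent coefficients the theory
of \cite{FG,OW,BDH} has been extended in \cite{GH,OSSW}, and
\eqref{eq:formal} is solved in one space dimension in \cite{BGHZ}. In that
regime the leading coefficients are not renormalised.
\item Critical equations at logarithmically weak coupling have been studied for
linear multiplicative noise \cite{CSZ}, for the anisotropic KPZ equation
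\cite{CET} and for the four dimensional Anderson model \cite{DS}. Flows of
nonlinearities were found by Dunlap, Gu and Graham \cite{DGu,DGr} for the
nonlinear stochastic heat equation, and by Armegioiu, Goldman, Grotto and
Trevisan \cite{AGGT} for the elliptic problem behind random matching. Each of
these problems is linear, convex, has a Gaussian invariant measure or has its
nonlinearity inside an It\^o integral. Eq.~\eqref{eq:formal} has none of these
features.
\item The flow \eqref{eq:ricci} has been established in the sense of formal
power series \cite{Ngu,CDDR}. Beyond perturbation theory, for spheres,
Gaw\k{e}dzki and Kupiainen \cite{GK86} constructed the hierarchical model and
Ba{\l}aban \cite{Bal95} developed a low temperature renormalisation group which
also controls large fields. We are not aware of an earlier non-perturbative
derivation of \eqref{eq:ricci} for general homogeneous targets.
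\end{itemize}
Several tools are borrowed. Block spins with a constraint on the average and
their Gaussian fixed point are those of \cite{GK80}, the averaging of one-forms
is that of \cite{Bal84}, and the classical nonlinear fixed point appears in
\cite{HN}. The use of a Langevin dynamics to differentiate a convex integral
follows \cite{HS,FS}. Reading the flow from twisted boundary conditions is
common in physics \cite{Cha}. Large fields are excluded by the Gaussian
domination of \cite{FSS}.

\medskip

Section~\ref{s:block} sets up the decomposition of a configuration into blocks.
Section~\ref{s:template} solves the template problem and estimates one step of
the iteration. The flow of the metric is computed in Section~\ref{s:renorm}.
Section~\ref{s:ansatz} compares \eqref{eq:ansatz} with $\mu$, and
Section~\ref{s:corr} completes the proof of Theorem~\ref{th:main}. The linear
estimates are proved in Appendix~\ref{s:linear}.

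\medskip

\paragraph{Notations} We put $N=1/\varepsilon$ and use lattice units. Sites are
the unit squares of the plane, labelled by $\Z^2$, and distances are taken in
the maximum norm. Fields on a discrete torus $\Lambda$ are identified with
periodic fields, so the torus with one site has two edges. An edge field $A$
changes sign when an edge is reversed. It is \emph{constant}, and written
$(a_1,a_2)$, if it depends only on the direction of the edge. The discrete
gradient and curl are $\nabla$ and $\dd$.

Let $H$ be the stabiliser of $o$ and $\fg=\fh\oplus\fm$ the orthogonal splitting
for the Hilbert--Schmidt product. We identify $\fm$ with $T_oM$, and invariant
symmetric tensors on $M$ with $\Ad_H$--invariant forms on $\fg$ having $\fh$ in
their kernel. On invariant metrics \eqref{eq:ricci} is a smooth ODE.

For a map $F$ from fields to fields, $D^iF$ has a kernel with an output index
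$x_0$ and $i$ input indices. Its \emph{majorant} $|D^iF|$ is the supremum of the
norm of this kernel over the domain of $F$, and
\[
\|D^iF\|:=\sup_{x_0}\sum_{x_1,\dots,x_i}(1+\diam\{x_0,\dots,x_i\})\,
|D^iF|(x_0;x_1,\dots,x_i).
\]
For a real function $S$ we apply this to $F=DS$. The norm is submultiplicative
when the output of one kernel is inserted in an input of another. Our majorants
are invariant under translations by blocks, so choosing another index as the
output changes the norm at most by a factor depending on the block size. A norm
convergent sum of kernels built by these two operations is called a \emph{tree
expression}. Periodisation from $\Z^2$ to a torus does not increase norms and
commutes with tree expressions. Unless indicated, constants do not depend on the
size of the torus.

\section{Nonlinear block decomposition}\label{s:block}

Cut $\Lambda$ into blocks of side $L$. They are the sites of a coarse torus
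$\Lambda'$, and $x'$ denotes the block containing $x$. Let $\cZ$ be the space of
site fields with zero sum on every block. For a coarse edge field $A$, let
$I_0A(xy)=A(x'y')$ if the fine edge $xy$ joins two blocks, and $I_0A(xy)=0$
otherwise. The next lemma is proved in Appendix~\ref{s:linear}.

\begin{lemma}\label{l:linear}
There is a symmetric operator $K$ on edge fields, independent of $L$, and there
are operators $I,\Omega,\Theta$ from coarse to fine fields, all with
exponentially decaying kernels and covariant under the lattice symmetries, such
that the following holds.
\begin{enumerate}[(i)]
\item $K\geqslant1$ and $KA=A$ for constant $A$. The Gaussian field with action
$\frac12\langle\nabla\varphi,K\nabla\varphi\rangle$ is the field of averages
over the sites of the continuum free field.
\item $IA=A/L$ for constant $A$. With $C,c$ independent of $L$, for parallel
fine edges $e,\tilde e$ at distance at most $L$,
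\[
|I(e,e')|+\frac{|I(e,e')-I(\tilde e,e')|}{(|e-\tilde e|/L)^{1/2}}
\leqslant\frac CL\exp(-c|e/L-e'|).
\]
\item $I^*KI=K$, and $\langle\nabla\zeta,KIA\rangle=0$ for $\zeta\in\cZ$. The
inverse $\sC$ of $\nabla^*K\nabla$ on $\cZ$ decays exponentially.
\item $I=I_0+\nabla\Omega+\Theta\dd$, and $\Omega$ takes values in $\cZ$.
\item Let $\Pi$ be the orthogonal projection on $\nabla\cZ$. Then
$I^\circ:=(1-\Pi)I$ agrees with $I$ on constants and satisfies (iv) with another
$\Omega$. Moreover $K^\circ:=(I^\circ)^*I^\circ$ satisfies
$\|K^\circ-K\|\leqslant CL^{-1/2}$.
\end{enumerate}
\end{lemma}

All the contraction in our argument comes from the following estimate.

\begin{lemma}\label{l:contr}
Let $T$ be a symmetric $i$--linear form on fine edge fields. If
$3\leqslant i\leqslant5$ then $\|T\circ I\|\leqslant CL^{-1}\|T\|$, also when
$T$ and $I$ are replaced by their majorants. If $i=2$ and $T$ annihilates
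constant fields, then $\|T\circ I\|\leqslant CL^{-1/2}\|T\|$.
\end{lemma}

\begin{proof}
By (ii) the weighted sum of $|I(e,e')|$ over $e'$ is at most $C/L$, and over $e$
it is at most $CL$. This gives the factor $CL^{2-i}$. In the second case we may
replace $I(e_2,\cdot)$ by $I(e_2,\cdot)-I(\tilde e_2,\cdot)$, where $\tilde e_2$
has the direction of $e_2$ and the base point of $e_1$. With $R=|e_1-e_2|$, the
weighted sum of this difference is at most
$CL^{-1}\max((R/L)^{1/2},R/L)\leqslant CL^{-3/2}(1+R)$.
\end{proof}

\subsection{Barycentres}

Let $Q$ be a block. For $k\in G$ and $\phi\in\fm^Q$ with zero sum consider the
configuration $(ke^{\phi_x}o)_{x\in Q}$. By the tubular neighbourhood theorem,
every configuration close to the diagonal of $M^Q$ has this form with $\phi$
small, uniquely up to $(k,\phi)\mapsto(kh,\Ad_{h^{-1}}\phi)$, $h\in H$. We call
$ko$ its \emph{barycentre}. By invariance, in these variables
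\begin{equation}\label{eq:jac}
\prod_{x\in Q}\nu(\dd u_x)=\text{const}\cdot e^{-\jmath_Q(\phi)}\,\dd k\,\dd\phi
\end{equation}
with $\jmath_Q$ smooth and symmetric in the sites. For $v,\phi\in\fm$ we have
$e^ve^\phi o=e^wo$ with $w=v+\phi+\frac12[v,\phi]_\fm$ up to cubic terms. Hence
in the \emph{canonical coordinates} $\phi\mapsto e^\phi o$ the barycentre is the
arithmetic mean up to cubic terms.

These coordinates are adapted to every invariant metric $g$: if $(a_i)$ is a
$g$--orthonormal basis of $\fm$, then
\begin{equation}\label{eq:lap}
\Delta_gf(ko)=\sum_i\partial_t^2f(ke^{ta_i}o)\big|_{t=0}.
\end{equation}
Indeed the left invariant fields $a_i$ are skew--adjoint in $L^2(G)$ and the
volume of $g$ is proportional to $\nu$, so the two sides have the same Dirichlet
form.

\subsection{Frames}

Fix a small $\delta>0$. A \emph{frame} is a site field $k$ with values in $G$
and small increments. It determines the configuration $ko$ and the $\fg$--valued
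edge field
\[
A(xy)=\delta^{-1}\log(k_x^{-1}k_y).
\]
Let $A$ be any $\fg$--valued coarse edge field with $|A|_\infty<1$, and let
$\zeta\in\cZ$ be $\fm$--valued with $|\zeta|_\infty<1/4$. Define
\begin{gather}
\phi=\zeta+(\Omega A)_\fm,\qquad
r_x(A,\zeta)=e^{\delta\phi_x}e^{\delta(\Omega A)_\fh(x)},\qquad
\jmath(A,\zeta)=\sum_Q\jmath_Q(\delta\phi),\label{eq:r}\\
\Psi(A,\zeta)(xy)=\delta^{-1}\log\big(r_x^{-1}e^{\delta I_0A(xy)}r_y\big)
+\Theta F_A(xy).\notag
\end{gather}
Here $F_A$ is $\delta^{-1}$ times the logarithm of the product of the
$e^{\delta A}$ around a plaquette, averaged over the four starting corners. The
definitions are covariant under the lattice symmetries and under $\Ad_H$.

\begin{lemma}\label{l:psi}
If $A$ is the edge field of a frame $k'$ on $\Z^2$, then $\Psi(A,\zeta)$ is the
edge field of $k_x=k'_{x'}r_x$, and $k'o$ is the field of barycentres of $ko$.
For general $A$ the map $\Psi-IA-\nabla\zeta$ vanishes at the origin with its
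first derivative. Its values, and the norms of its derivatives and of those of
$\jmath$ up to order five, are at most $C_L\delta$. In particular
$|\Psi|_\infty<1$ if $L$ is large and $\delta$ is small.
\end{lemma}

\begin{proof}
For the edge field of a frame $F_A=0$. Also $\phi\in\cZ$ and the second factor
of $r_x$ fixes $o$, which gives the first claim. The linear part of $\Psi$ is
$\nabla\zeta+(\nabla\Omega+I_0+\Theta\dd)A=\nabla\zeta+IA$. By the
Campbell--Hausdorff formula the rest is $\delta$ times a composition of smooth
local maps and decaying kernels. Finally $|IA|_\infty\leqslant C/L$ and
$|\nabla\zeta|_\infty\leqslant1/2$.
\end{proof}

\section{The template problem}\label{s:template}

Set $\gamma^2=1/(\beta\delta^2)$. If $A$ is the edge field of a frame of $u$,
then $\beta\mathscr H(u)=\gamma^{-2}S_0(A)$, where
\begin{equation}\label{eq:S0}
S_0(A)=\frac1{2\delta^2}\sum_e|e^{\delta A(e)}o-o|^2 .
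\end{equation}
By an \emph{action} we mean a smooth function $S$ on $\{|A|_\infty<1\}$, with
$S(0)=0$, invariant under all the symmetries of $\Lambda$. The symmetries imply
$DS(0)=0$. They also imply that there is a symmetric form $\sg[S]$ on $\fg$ with
\[
D^2S(0)[A,A]=|\Lambda|\big(\sg[S](a_1,a_1)+\sg[S](a_2,a_2)\big)
\quad\text{for constant }A=(a_1,a_2).
\]
Thus $\kappa[S]:=D^2S(0)-K\otimes\sg[S]$ annihilates constant fields. We write
$q_g(A)=\frac12\langle A,(K\otimes g)A\rangle$ and $q=q_{g_0}$.

\begin{definition}
An action is \emph{admissible} if $|\sg[S]-g_0|\leqslant\delta$ and
\[
\nn S:=\|\kappa[S]\|+\sum_{i=3}^5\|D^iS\|\leqslant\rho .
\]
Its \emph{jet} is $J[S]=(D^iS(0))_{i=2,3,4}$. For jets, on a torus or on $\Z^2$,
we define $\sg$, $\kappa$, $\nn\cdot$ and admissibility in the same way.
\end{definition}

The constants are chosen in this order: a large power of two $L$, a small
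$\rho$, a large $\bar L$ (Lemma~\ref{l:first}), a small $\delta$, and $\tau_0$.
The parameter $\gamma$ is smaller than all of them require. In $O(\cdot)$ and
$\lesssim$ the constants may depend on $L,\rho,\bar L,\delta$.

Let $\theta:\cZ\to\cZ$ multiply $\zeta$ on each block $Q$ by a smooth cutoff
function of the Euclidean norm $|\zeta|_Q$, equal to one on $[0,1/8]$ and to
zero on $[1/5,\infty)$. The next action $S'$ is defined on $\Lambda'$ by
$S'(0)=0$ and
\begin{equation}\label{eq:rg}
e^{-S'(A)/\gamma^2}\propto\int_\cZ\exp\Big(-\frac{S(\Psi(A,\theta\zeta))
+q(\nabla\zeta)-q(\nabla\theta\zeta)}{\gamma^2}-\jmath(A,\theta\zeta)\Big)
\dd\zeta .
\end{equation}
The exponent equals $-\gamma^{-2}(q(A)+q(\nabla\zeta)+W(A,\zeta))$, where by
Lemma~\ref{l:linear}(iii)
\[
W(A,\zeta)=S(\Psi(A,\theta\zeta))-q(IA+\nabla\theta\zeta)
+\gamma^2\jmath(A,\theta\zeta).
\]
For $\gamma=0$ we set $S'=q+\min_\zeta(q(\nabla\zeta)+W)$. If $S$ is admissible,
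Taylor's formula gives $\|D^i(S-q)\|\leqslant C\rho$ for
$1\leqslant i\leqslant5$, and then Lemma~\ref{l:psi} gives
\begin{equation}\label{eq:W}
\|D^iW\|\leqslant C_L\rho,\qquad1\leqslant i\leqslant5 .
\end{equation}
In particular $q(\nabla\zeta)+W$ is uniformly convex in $\zeta$.

Let $\sC_0=\sC\otimes g_0^{-1}$. The template problem, with parameter $A$ and
input a continuous path $\eta:(-\infty,0]\to\cZ$ of polynomial growth, is
\begin{equation}\label{eq:template}
\zeta_t=\eta_t-\int_{-\infty}^te^{s-t}\,\sC_0\,\partial_\zeta W(A,\zeta_s)\,\dd s .
\end{equation}
Derivatives in $\eta$ are measures in the time variable, and in their norm we
take the total mass. Let $\vartheta$ be the stationary Ornstein--Uhlenbeck
process with covariance $e^{-|t-s|}\sC_0$.

\begin{lemma}\label{l:template}
For admissible $S$, eq.~\eqref{eq:template} has a unique solution
$\zeta_t(A,\eta)$. The values of $\zeta-\eta$, and the norms of its derivatives
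up to order four in $(A,\eta,\gamma^2)$, are at most $C_L\rho$. The law of
$\zeta_0(A,\gamma\vartheta)$ is the normalised integrand of \eqref{eq:rg}, and
\begin{equation}\label{eq:force}
DS'(A)=Dq(A)+\E\,\partial_AW(A,\zeta_0(A,\gamma\vartheta)).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:W} the equation for $\zeta-\eta$ is a contraction in $L^\infty$,
with constant $C_L\rho\leqslant1/2$. A derivative of order $i\leqslant4$ solves
the linearised equation. Its source is a composition of a derivative of $W$ of
order at most $i+1$ with lower derivatives of $\zeta$ and with derivatives of
the input. The Neumann series of the linearised equation converges at the level
of majorants, with exponential decay in time, and the bounds follow by induction
on $i$. For $\eta=\gamma\vartheta$ the process $\zeta$ is the stationary
solution of
\[
\dd\zeta=-\sC_0\,\partial_\zeta(q(\nabla\zeta)+W)\,\dd t
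+\gamma\sqrt{2\sC_0}\,\dd B,
\]
which identifies its law. Differentiating \eqref{eq:rg} gives \eqref{eq:force}.
\end{proof}

In \eqref{eq:force} there is no negative power of $\gamma$, and five derivatives
of $S'$ involve only five derivatives of $S$. This allows us to iterate.

\begin{lemma}[One step]\label{l:step}
If $S$ is admissible then $\nn{S'}\leqslant\rho$, and with $J=J[S]$
\begin{equation}\label{eq:step}
J[S']=\cT J+O(\gamma),\qquad\sg[S']=\sg[S]+\gamma^2b_\Lambda(J)+O(\gamma^3).
\end{equation}
The maps $\cT$ and $b_\Lambda$ are defined on all admissible jets, also on
$\Z^2$, and satisfy:
\begin{enumerate}[(a)]
\item $\cT$ preserves $\sg$, admissibility and the condition $\kappa=0$. It
commutes with periodisation, and
$\nn{\cT J-\cT\tilde J}\leqslant\frac12\nn{J-\tilde J}+|\sg[J]-\sg[\tilde J]|$.
\item $b_\Lambda$ is bounded and Lipschitz, uniformly in $\Lambda$. If
$J_\Lambda$ is the periodisation of a jet $J$ on $\Z^2$, then
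$|b_\Lambda(J_\Lambda)-b_{\Z^2}(J)|\lesssim|\Lambda|^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:force} in $A$. A term in which a derivative falls on
$\zeta_0$ has norm at most $C_L\rho^2$. In the remaining term we use
Lemma~\ref{l:psi}. For $2\leqslant i\leqslant5$ we obtain
\begin{equation}\label{eq:lead}
\big\|D^iS'-D^iq-\E[D^i(S-q)(\Psi)]\circ I\big\|\leqslant C_L(\rho^2+\delta).
\end{equation}

A derivative of \eqref{eq:force} in $\gamma$ either acts on $\gamma^2\jmath$ or
inserts $\vartheta$ in an input of a kernel with deterministic majorant. The
variables $\vartheta_s(x)$ have bounded moments. Hence
$\gamma\mapsto D^iS'(0)$ has $5-i$ derivatives bounded in norm by $C_L$. It is
even, because $-\vartheta$ has the law of $\vartheta$. Let $\cT J$ be the jet of
$S'$ at $\gamma=0$ and let $b_\Lambda$ be the coefficient of $\gamma^2$ in
$\sg[S']$. At $\gamma=0$, $A=0$ we have $\zeta=0$, so both depend only on $J$.
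At $\gamma=0$,
\[
D^2S'(0)[A,A]=\min_{\zeta\in\cZ}D^2S(0)[IA+\nabla\zeta,IA+\nabla\zeta].
\]
For constant $A$ the field $D^2S(0)IA$ is constant, hence orthogonal to
gradients, and the minimum is attained at $\zeta=0$. So $\cT$ preserves $\sg$,
and \eqref{eq:step} follows. By Lemma~\ref{l:linear}(iii), $\cT$ also preserves
$\kappa=0$. We now apply Lemma~\ref{l:contr} to \eqref{eq:lead}, taking
$\gamma=0$, $A=0$ when $i=2$ and using $q_g\circ I=q_g$. This gives
\[
\nn{S'}\leqslant CL^{-1/2}\rho+C_L(\rho^2+\delta+\gamma^2)\leqslant\rho .
\]

The Neumann series of Lemma~\ref{l:template} writes $\cT J-J\circ I$ as a tree
expression in $J-J[q]$. It converges for every admissible jet, also on $\Z^2$.
Each of its terms contains a factor of size $C_L\delta$ or at least two factors
$J-J[q]$. It is therefore bounded by $C_L(\rho^2+\delta)$ and has Lipschitz
constant at most $C_L\rho$. Together with Lemma~\ref{l:contr} this proves (a).

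Let $V(A,\eta,\gamma^2)=\partial_AW(A,\zeta_0(A,\eta))$. The coefficient of
$\gamma^2$ in $D^2S'(0)$ is the sum of $\partial_{\gamma^2}D_AV$ and of
$\frac12D_\eta^2D_AV$ contracted with the covariance of $\vartheta$, the
derivatives being taken at the origin. These derivatives are again tree
expressions, so $b_\Lambda$ is bounded and Lipschitz. Moreover
$b_\Lambda(J_\Lambda)$ is obtained from $b_{\Z^2}(J)$ by replacing $\sC(x,y)$ in
the last contraction by its periodisation. The difference of these two kernels
is $\lesssim(1+|x-y|)|\Lambda|^{-1/2}$, and the weight in the norm gives (b).
\end{proof}

The action \eqref{eq:S0} is not admissible, since its Hessian is $1\otimes g_0$.
The same is true of the comparison actions
\begin{equation}\label{eq:Sg}
S_0^g(A)=\frac1{2\delta^2}\sum_e\operatorname{dist}_g(o,e^{\delta A(e)}o)^2,
\end{equation}
where $g$ is an invariant metric with $|g-g_0|<\delta$. We therefore modify the
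first step. We use blocks of side $L_0\in[\bar L,L\bar L)$, the operator
$I^\circ$ and its $\Omega$ in place of $I$, and in $q$ and $\sC$ we replace $K$
by $1$ on the fine lattice and by $K^\circ$ on the coarse one.

\begin{lemma}\label{l:first}
Starting from \eqref{eq:S0} or \eqref{eq:Sg}, Lemma~\ref{l:template} holds for
the first step with $C_{L_0}\delta$ in place of $C_L\rho$. The new action
satisfies $\nn{S_1}\leqslant\rho$ and $\sg[S_1]=\sg[S_0]+O(\gamma^2)$.
\end{lemma}

\begin{proof}
We have $|I^\circ A+\nabla\zeta|_2^2=\langle A,K^\circ A\rangle+|\nabla\zeta|_2^2$.
The initial action is defined on a ball of radius of order $1/\delta$, and on
bounded sets it differs from $\frac12\sum_eg_0(A(e),A(e))$ by terms of order
$\delta$. So \eqref{eq:W} holds with $C_{L_0}\delta$ and the previous proofs
apply. By Lemma~\ref{l:linear}(v),
$\nn{S_1}\leqslant C\bar L^{-1/2}+C_{L_0}\delta$.
\end{proof}

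\section{Renormalization}\label{s:renorm}

Every large power of two can be written $N=L_0L^{n-1}$ with $L_0$ as above. Put
$\ell_0=1$, $\ell_j=L_0L^{j-1}$ and $\tau_j=\log\ell_j/(4\pi\beta)$. Let
$\Lambda_j$ be the torus of side $N/\ell_j$ and let $S_j$ be the action on
$\Lambda_j$ obtained from \eqref{eq:S0} after $j$ steps. Write $g_j=\sg[S_j]$.

\begin{theorem}\label{th:flow}
If $\tau_0$ is small, then for $1\leqslant j\leqslant n$ the action $S_j$ is
admissible and
\[
|g_j-g(\tau_j)|\lesssim\gamma,\qquad\|\kappa[S_j]\|\lesssim\gamma+2^{-j}.
\]
\end{theorem}

\begin{proof}
Each step changes $g_j$ by $O(\gamma^2)$, and $n\gamma^2\lesssim\tau_0$. For
small $\tau_0$, Lemmas~\ref{l:step} and~\ref{l:first} give admissibility by
induction. We may also assume $|g(s)-g_0|<\delta$ for $s\leqslant\tau_0$.

For each symmetric form $g$ on $\fg$ with $|g-g_0|\leqslant\delta$, the map
$\cT$ has a unique admissible fixed point $J^*(g)$ on $\Z^2$ with $\sg=g$. It is
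Lipschitz in $g$ and has $\kappa=0$. Let $d_j$ be the distance in $\nn\cdot$
between $J[S_j]$ and the periodisation of $J^*(g_j)$. By Lemma~\ref{l:step},
$d_{j+1}\leqslant d_j/2+O(\gamma)$. Hence $d_j\lesssim2^{-j}+\gamma$, which
bounds $\kappa[S_j]$. With the Lipschitz function $b(g):=b_{\Z^2}(J^*(g))$ we
get
\begin{equation}\label{eq:euler}
g_{j+1}-g_j=\gamma^2\big(b(g_j)+O(\gamma+2^{-j}+2^{j-n})\big),\qquad0\leqslant j<n .
\end{equation}
By Lemma~\ref{l:ricci} below, $g(\tau_j)$ satisfies the same recursion. The
errors add up to $O(\gamma)$, and Gronwall's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{l:ricci}
For every invariant metric $g$ with $|g-g_0|<\delta$ we have
$b(g)=-\delta^2\frac{\log L}{2\pi}\Ric(g)$.
\end{lemma}

\begin{proof}
Start the iteration from \eqref{eq:Sg}, keep $n$ fixed and let $\gamma\to0$. The
derivation of \eqref{eq:euler} applies and gives
\begin{equation}\label{eq:nb}
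\limsup_{\gamma\to0}|\gamma^{-2}(g_n-g)-n\,b(g)|\lesssim1
\end{equation}
uniformly in $n$. We compute the same quantity by Laplace's method.

\emph{Reduction to a determinant.} Take $A=(a,0)$ on the one point torus
$\Lambda_n$, with $a\in\fg$ small. Iterating \eqref{eq:rg} writes
$e^{-S_n(A)/\gamma^2}$ as an integral over the $n$ fields $\zeta$, with a phase
which does not depend on $\gamma$ and grows quadratically. For $a=0$ the phase
has a unique, nondegenerate minimum at the origin. Indeed, minimising
successively from the finest scale is the iteration with $\gamma=0$, in which
each problem is uniformly convex. So Laplace's expansion holds with derivatives
in $a$, and involves only a neighbourhood of the origin, where $\theta$ is the
identity.

The field $A$ comes from the frame $e^{\delta x_1a}$ on $\Z^2$. By
Lemma~\ref{l:psi} and \eqref{eq:jac}, we are integrating over the configurations
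with $u_{x+(N,0)}=e^{\delta a}u_x$ and $u_{x+(0,N)}=u_x$ whose iterated
barycentre over the fundamental square is $o$. Put $\alpha=\delta a/N$, measure
$x$ from the centre of the square and write
\[
u_x=e^{x_1\alpha}w_x,\qquad w_x=\exp^g_o(v_x),
\]
with $v$ periodic. The energy is
\[
\mathscr H_\alpha(v)=\frac12\sum_x\operatorname{dist}_g(w_x,e^\alpha w_{x+(1,0)})^2
+\operatorname{dist}_g(w_x,w_{x+(0,1)})^2 .
\]
Let $\cC_\alpha(v)$ be the iterated barycentre in canonical coordinates. The
gradient $D\mathscr H_\alpha(0)$ is constant in $x$. It is even in $\alpha$ and
so is $\cC_\alpha(0)$, hence both are $O_N(|\alpha|^2)$. By the implicit
function theorem the Lagrange multiplier $\lambda$ of the constrained minimum is
$O_N(|\alpha|^2)$, and the minimiser $v^*$ is a constant field of that size up
to $O_N(|\alpha|^3)$. The density of $\nu$ is stationary at $o$ in both systems
of coordinates. Therefore, up to a constant and to $O_N(|\alpha|^3)$, the
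coefficient of $\gamma^2$ in $S_n(A)$ is $\frac12\log\mathcal D(\alpha,v^*,\lambda)$,
where
\[
\mathcal D(\alpha,v,\lambda)=\left|\det\begin{pmatrix}
D^2\mathscr H_\alpha-\lambda\cdot D^2\cC_\alpha&D\cC_\alpha^T\\
D\cC_\alpha&0\end{pmatrix}(v)\right| .
\]
To second order in $\alpha$ the contributions of $v^*$, of $\lambda$ and of
$\alpha$ can be computed separately.

\emph{The minimiser and the multiplier.} For constant $v$, $\mathcal D(0,v,0)$
is the determinant of the untwisted problem with another value of the
barycentre. By $G$--invariance it has no term linear in $v$. Next, let
$v+U(v,v)+\cdots$ be the change from normal to canonical coordinates. By
\eqref{eq:lap}, $\tr_gU=0$. In canonical coordinates the barycentre has no
quadratic term, so the quadratic part of $\cC_0$ is $\avg_xU(v_x,v_x)$. The
derivative of $\log\mathcal D$ in $\lambda$ is proportional to its trace against
$(-\Delta)^{-1}\otimes g^{-1}$, and vanishes.

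\emph{The constraint.} It remains to expand $\mathcal D(\alpha,0,0)$. The
Hessian $\sH=D^2\mathscr H_\alpha(0)$ is translation invariant, so it splits as
$\sH_0\oplus\sH_\perp$ on constant and mean zero fields. Split
$D\cC_\alpha(0)=(B_0,B_\perp)$ in the same way. Since $\sH_0=O_N(|\alpha|^2)$
and $B_\perp=O_N(|\alpha|)$, the Schur complement formula gives
\[
\log\mathcal D(\alpha,0,0)=\log\det\sH_\perp+2\log|\det B_0|+O_N(|\alpha|^4).
\]
Let $m_\alpha(w)$ be the barycentre of the points $e^{x_1\alpha}w$ over a
centred block. It is even in $\alpha$, so $m_\alpha=\mathrm{id}+O(|\alpha|^2)$
in $C^1$. By equivariance, on constant fields $\cC_\alpha$ is the composition of
the maps $m_{\ell_j\alpha}$, $j<n$. The quadratic term of $\log|\det B_0|$ is
therefore $O(\sum_j\ell_j^2|\alpha|^2)=O(N^2|\alpha|^2)$, uniformly in $n$.

\emph{The Hessian.} Let $\mathcal R$ be the Jacobi curvature operator of $g$ in
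the direction $\alpha o$, so that $\tr\mathcal R=\Ric(\alpha,\alpha)$. Let
$\mathcal O$ be the differential of $e^\alpha$ at $o$, followed by parallel
transport back to $o$ along the shortest geodesic. It is orthogonal, with
eigenvalues $e^{i\sigma_l}$, where $\sigma_l=O(|\alpha|)$ and $\sum_l\sigma_l=0$.
By the second variation formula, a horizontal edge with end values $v,\tilde v$
contributes
\[
|\mathcal O\tilde v-v|_g^2-\int_0^1g(\mathcal Rv_t,v_t)\,\dd t+O(|\alpha|^3),
\qquad v_t=(1-t)v+t\tilde v,
\]
to $\sH$. Let $\omega(p)=4-2\cos p_1-2\cos p_2$. The symbol of $\sH$ is the sum
of a matrix with eigenvalues $\omega(p_1+\sigma_l,p_2)$ and of
$-\frac13(2+\cos p_1)\mathcal R$, up to $O(|\alpha|^3)$. So $\log\det\sH_\perp$
has no linear term, and its quadratic term is
\[
\frac12\sum_l\sigma_l^2\sum_{p\neq0}\partial_1^2\log\omega(p)
-\Ric(\alpha,\alpha)\sum_{p\neq0}\frac{2+\cos p_1}{3\,\omega(p)},
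\]
with $p$ in the dual torus. By symmetry we may replace $\partial_1^2$ by half
the Laplacian. The Laplacian of $\log\omega$ is bounded for $p\neq0$, because
$\log|p|$ is harmonic. So the first sum over $p$ is $O(N^2)$. The second one is
$N^2(\frac1{2\pi}\log N+O(1))$.

Recalling that $N\alpha=\delta a$, we have shown
\[
\lim_{\gamma\to0}\gamma^{-2}(g_n-g)=-\delta^2\frac{\log N}{2\pi}\Ric(g)+O(1)
\]
uniformly in $n$. Compare with \eqref{eq:nb}, divide by $n$ and let
$n\to\infty$.
\end{proof}

\section{Multiscale Ansatz}\label{s:ansatz}

We can now define \eqref{eq:ansatz}. Let $k^{(n)}$ be Haar distributed on $G$,
let $A^{(n)}=0$ and let $\vartheta^{(j)}$ be independent Ornstein--Uhlenbeck
processes on the $\Lambda_j$. Using the template problem of $S_j$, set for
$j=n-1,\dots,0$
\begin{gather*}
\zeta^{(j)}=\zeta_0(A^{(j+1)},\gamma\vartheta^{(j)}),\qquad
A^{(j)}=\Psi(A^{(j+1)},\theta\zeta^{(j)}),\\
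r^{(j)}=r(A^{(j+1)},\theta\zeta^{(j)}),\qquad
k^{(j)}_x=k^{(j+1)}_{x'}r^{(j)}_x,\qquad u^{(j)}=k^{(j)}o .
\end{gather*}
We write $\phi^{(j)}$ for the corresponding field in \eqref{eq:r}. By
Lemma~\ref{l:psi}, $A^{(j)}$ is the edge field of $k^{(j)}$ and $u^{(j+1)}$ is
the field of barycentres of $u^{(j)}$.

\begin{theorem}\label{th:tv}
If $\tau_0$ is small, the total variation distance between $\mu$ and the law of
$u^{(0)}$ is $O(N^{-3})$.
\end{theorem}

We need to know that a typical configuration of $\mu$ has iterated barycentres
with small increments. For a square $Q$ let $\bar u_Q\in\R^D$ be the arithmetic
mean, and set
\[
\|u\|_*^2=\max_Q\avg_{x\in Q}|u_x-\bar u_Q|^2 .
\]

\begin{lemma}\label{l:bmo}
For $\varsigma>0$ we have
$\mu(\|u\|_*>\varsigma)\leqslant N^Ce^{-c\beta\varsigma^2}$.
\end{lemma}

\begin{proof}
Gaussian domination \cite{FSS} states that, on a torus of even side and for any
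compactly supported single site measure in \eqref{eq:gibbs},
\[
\int e^{\langle\psi,u\rangle}\dd\mu\leqslant
e^{\langle\psi,(-\Delta)^{-1}\psi\rangle/(2\beta)}\qquad\text{if }\sum_x\psi_x=0 .
\]
Write $\avg_Q|u-\bar u_Q|^2=|Tu|^2$ and $\Sigma=T(-\Delta)^{-1}T^*$. The
operator norm of $\Sigma$ is bounded, by the Poincar\'e inequality on $Q$, and
$\tr\Sigma\leqslant C\log N$. Take $\psi=\sqrt{2c\beta}\,T^*Z$ and average over
a standard Gaussian vector $Z$. For small $c$,
\[
\int e^{c\beta|Tu|^2}\dd\mu\leqslant\det(1-2c\Sigma)^{-1/2}\leqslant N^C .
\]
There are at most $N^3$ squares.
\end{proof}

\begin{lemma}\label{l:bar}
If $\varsigma$ is small and $\|u\|_*\leqslant\varsigma$, then for every block
$Q$ of every level the iterated barycentre exists and lies within $\varsigma$ of
$\bar u_Q$.
\end{lemma}

\begin{proof}
Assume this for the levels below $j$. For a block $Q$ of level $j$, the
barycentres of its children are within $O(\varsigma)$ of $\bar u_Q$. So its own
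barycentre exists and has the same property.

For a block $Q$ of level $l\leqslant j$ choose $x$ uniformly in $Q$. Let $X_i$
be the barycentre of the block of level $i$ containing $x$, and let $\E_i$ be the
expectation given that block. Put $v_i=\E_i|X_{i-1}-X_i|^2$. The fields $\phi$
have zero sum, so
\begin{equation}\label{eq:drift}
|\E_i(X_{i-1}-X_i)|\lesssim v_i .
\end{equation}
Let $V$ be the largest value of $\E\sum_{i\leqslant l}v_i$ over these blocks,
and let $Q$ attain it. Put $X_i^*=\max_{i\leqslant i'\leqslant l}|X_{i'}-\bar u_Q|$
and $X^*_{l+1}=0$. Doob's inequality for the arithmetic means gives
$\E X_1^*\lesssim\varsigma$. Expanding the square, using \eqref{eq:drift} and
summing by parts,
\begin{align*}
\varsigma^2\geqslant\E|X_0-\bar u_Q|^2&\geqslant V-C\,\E\sum_iX_i^*v_i\\
&=V-C\,\E\sum_i(X_i^*-X_{i+1}^*)\,\E_i\sum_{i'\leqslant i}v_{i'}
\geqslant V-C'\varsigma V .
\end{align*}
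So $V\leqslant2\varsigma^2$. By \eqref{eq:drift}, each barycentre of level $j$
differs from the arithmetic mean by $O(\varsigma^2)\leqslant\varsigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tv}]
Let $\mathcal A$ be the event that $|\zeta^{(j)}|_Q<1/8$ for all $j$ and $Q$,
and let $\mathcal G\subset M^{\Lambda_0}$ be the set of configurations $u^{(0)}$
that it produces. By Lemma~\ref{l:template},
$|\zeta^{(j)}-\gamma\vartheta_0^{(j)}|_Q\leqslant1/16$. So the complement of
$\mathcal A$ has probability $\lesssim N^2e^{-c/\gamma^2}$.

On $\mathcal A$ the cutoff is the identity. The product of the normalised
integrands of \eqref{eq:rg} telescopes, and the density of the $\zeta^{(j)}$ is
proportional to
\[
\exp\Big(-\gamma^{-2}S_0(A^{(0)})-\sum_j\jmath(A^{(j+1)},\zeta^{(j)})\Big).
\]
A configuration in $\mathcal G$ determines its barycentres. Once a frame
$k^{(n)}$ of the last one is chosen, these determine all the $\zeta^{(j)}$. The
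shift from $\phi^{(j)}$ to $\zeta^{(j)}$ depends only on coarser variables.
Applying \eqref{eq:jac} at each level, we see that the law of $u^{(0)}$ given
$\mathcal A$ is $\mu(\,\cdot\,|\,\mathcal G)$.

Finally let $\|u\|_*\leqslant\varsigma$. By Lemma~\ref{l:bar}, neighbouring
barycentres of any level differ by $O(\varsigma)$. Reconstruct the frames
starting from the top. Since $|a_\fm|\lesssim|e^ao-o|$ for small $a\in\fg$, at
each level both $\delta A^{(j+1)}_\fm$ and $\delta\phi^{(j)}$ are
$O(\varsigma)$. If $\varsigma$ is small enough, \eqref{eq:r} gives
$|\zeta^{(j)}|_Q<1/8$, and Lemma~\ref{l:psi} allows us to continue. Thus
$u\in\mathcal G$. As $\beta\geqslant\log N/(4\pi\tau_0)$, Lemma~\ref{l:bmo}
shows that both exceptional probabilities are $O(N^{-3})$ for small $\tau_0$.
\end{proof}

\section{Correlations and fluctuations}\label{s:corr}

In this section $u=u^{(0)}$ and $\cF_j$ is generated by $k^{(n)}$ and the
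$\vartheta^{(i)}$, $i\geqslant j$. For $x\in\Lambda_0$, a field of level $j$ is
evaluated at the ancestor $x_j\in\Lambda_j$ of $x$. For random variables
$O(\cdot)$ is meant in every $L^p(\mathbb P)$, $p<\infty$, uniformly in the
site. Each $k_x^{(j)}$ is Haar distributed.

\begin{lemma}\label{l:infl}
For $f\in C^\infty(M)$ we have $\E[f(u_x)|\cF_j]=F_x(k_x^{(j)},A^{(j)})$. The
first two derivatives of $F_x$ have majorants with bounded sum, uniformly in
$x,j,N$. Moreover, for smooth $h$ on $M$ and $R$ on $M^{\Lambda_0}$,
\begin{gather}
|\Cov(f(u_x),h(u_y)|\cF_j)|\lesssim\gamma^2\qquad\text{if }|x-y|\geqslant\ell_j,
\label{eq:cov}\\
\Var(R(u)|\cF_j)\lesssim\gamma^2\ell_j^2\,
\E\Big[\sum_x|\nabla_xR(u)|^2\,\Big|\,\cF_j\Big].\label{eq:poinc}
\end{gather}
\end{lemma}

\begin{proof}
For $i\geqslant1$ the derivative of $A^{(i)}$ in $A^{(i+1)}$, with distances
measured in $\Lambda_{i+1}$, has norm at most $C/L+C_L\rho\leqslant1/2$. Its
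second derivative is bounded. By the chain rule, the first two derivatives of
$A^{(i)}$ in $A^{(j)}$ are $O(2^{i-j})$, and so are those of $r^{(i)}$ for
$0\leqslant i<j$. The $r^{(i)}_x$ are orthogonal matrices. Hence the first two
derivatives of the product $r_x^{(j-1)}\cdots r_x^{(0)}$ in $A^{(j)}$ are
bounded, which proves the first claim.

The process $\vartheta^{(i)}$ influences $u_x$ through $r^{(i)}_x$ and
$A^{(i)}$. So the derivative of $u_x$ in $\vartheta^{(i)}(y)$ has a
deterministic majorant, of total mass $\gamma m_i(x,y)$ in time, with
\[
\sum_{y\in\Lambda_i}(1+|x_i-y|)\,m_i(x,y)\lesssim1,\qquad
\sum_{x\in\Lambda_0}m_i(x,y)\lesssim\ell_i^2 .
\]
The second bound follows from the first by translation covariance. The
covariance of two functions of a Gaussian field is bounded by the pairing of the
majorants of their derivatives with the absolute value of the covariance kernel,
as one sees from the Gaussian interpolation formula. This bounds the left side
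of \eqref{eq:cov} by a multiple of
$\gamma^2\sum_{i<j}(1+|x_i-y_i|)^{-1}\lesssim\gamma^2$. By Schur's test $m_i$
has norm $O(\ell_i)$ on $\ell^2$, and the Gaussian Poincar\'e inequality gives
\eqref{eq:poinc}.
\end{proof}

To first order each scale is a free field with the running metric.

\begin{lemma}\label{l:gauss}
We have $A^{(j)},\phi^{(j)}=O(\gamma)$. For $j\geqslant1$ there is a centred
Gaussian field $Z^{(j)}$, linear in $\vartheta^{(j)}$ and with covariance
$\sC\otimes g(\tau_j)^{-1}$, with the following properties. Define
$\varphi^{(n)}=0$ and
\[
Y^{(j)}=Z^{(j)}+\Omega\nabla\varphi^{(j+1)},\qquad
\varphi^{(j)}_x=\varphi^{(j+1)}_{x'}+Y_x^{(j)} .
\]
Then $A^{(j)}-\gamma\nabla\varphi^{(j)}$ and $\phi^{(j)}-\gamma Y^{(j)}$ are
$O(\gamma^2+\gamma2^{-j})$. For $1\leqslant m\leqslant n-j$ and any block $Q$ of
$\Lambda_j$, we have $\E[Y^{(j)}|\cF_{j+m}]=O(2^{-m})$ and
\begin{equation}\label{eq:qv}
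\E\big[\avg_{x\in Q}Y_x^{(j)}\otimes Y_x^{(j)}\,\big|\,\cF_{j+m}\big]
=\frac{\log L}{2\pi}\,g(\tau_j)^{-1}+O(\gamma^2+2^{-m}).
\end{equation}
\end{lemma}

\begin{proof}
The contraction used in the previous proof gives
$\|A^{(j)}\|_{L^p}\leqslant\frac12\|A^{(j+1)}\|_{L^p}+O(\gamma)$ for
$j\geqslant1$, and the first claim follows. By Theorem~\ref{th:flow} and
Lemma~\ref{l:linear}(iii), the linearisation of $\partial_\zeta W$ at the origin
is $\partial_\zeta q_{g(\tau_j)-g_0}(\nabla\zeta)$, up to a kernel of norm
$O(\gamma+2^{-j})$. Let $Z^{(j)}$ be the value at time zero of the solution of
\eqref{eq:template} with this linear force and input $\vartheta^{(j)}$. It has
the stated covariance, and Taylor's formula gives
$\theta\zeta^{(j)}=\gamma Z^{(j)}+O(\gamma^2+\gamma2^{-j})$. By
Lemma~\ref{l:linear}(iv),
\[
\nabla\varphi^{(j)}=I\nabla\varphi^{(j+1)}+\nabla Z^{(j)} .
\]
Since $I$ has norm at most $1/2$ on $\ell^\infty$, the errors made at coarser
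levels are summable. For the same reason the coefficient of $Z^{(i)}$ in
$Y^{(j)}$ is $O(2^{j-i})$. So the conditional expectations in the statement
differ from the expectations by $O(2^{-m})$.

Replacing $g(\tau_i)$ by $g(\tau_j)$ for all $i>j$ changes the expectation in
\eqref{eq:qv} by $O(\gamma^2)$. After this change $\varphi^{(j)}$ has action
$q_{g(\tau_j)}(\nabla\varphi)$, by Lemma~\ref{l:linear}(iii), and is the field
of averages of a continuum free field. The expectation is then the difference
between the covariances of the averages over a square of side $1$ and a square
of side $L$. For the kernel $-\frac1{2\pi}\log|y|$ this difference is
$\frac1{2\pi}\log L$ by scaling. The correction due to the torus is
$O(2^{j-n})$.
\end{proof}

\begin{lemma}\label{l:heat}
For $f\in C^\infty(M)$, uniformly in $0\leqslant j\leqslant n$,
\[
\avg_x\E\big|\E[f(u_x)|\cF_j]-f_{\tau_j}(u_x^{(j)})\big|^2
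\lesssim\gamma^2\log^2\gamma .
\]
\end{lemma}

\begin{proof}
We have to estimate the sum over $i<j$ of the conditional expectations of
\[
f_{\tau_i}(u^{(i)}_x)-f_{\tau_{i+1}}(u_x^{(i+1)})=D_i(x)+E_i(x),
\]
where $E_i$ is the average of the left side over the block of level $i+1$. The
term $i=0$ is $O(\gamma)$. For $i\geqslant1$ expand
$f_{\tau_i}(k^{(i+1)}e^{\delta\phi^{(i)}}o)$ in $\phi^{(i)}$, and let $f'(k)$
and $f''(k)$ be the derivatives of $\phi\mapsto f_{\tau_i}(ke^\phi o)$ at zero.
The linear term has zero average over the block. Use Lemma~\ref{l:gauss},
eq.~\eqref{eq:lap} and $\tau_{i+1}-\tau_i=\delta^2\gamma^2\log L/(4\pi)$ to get
\begin{align*}
D_i&=\delta\gamma f'(k^{(i+1)})Y^{(i)}+O(\gamma^2+\gamma2^{-i}),\\
E_i&=\frac{\delta^2\gamma^2}2f''(k^{(i+1)}):\Big(\avg Y^{(i)}\otimes Y^{(i)}
-\frac{\log L}{2\pi}g(\tau_i)^{-1}\Big)+O(\gamma^3+\gamma^22^{-i}).
\end{align*}
Let $m=\min(j-i,\lceil\log_2(1/\gamma)\rceil)$. Replace $k^{(i+1)}$ by
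$k^{(i+m)}$, from which it differs by $O(m\gamma)$, and condition first on
$\cF_{i+m}$. With $e_i=\gamma|\log\gamma|+2^{-i}+2^{i-j}$ we obtain
\[
\E[D_i|\cF_j]=O(\gamma e_i),\qquad\E[E_i|\cF_j]=O(\gamma^2e_i).
\]
Since $n\lesssim\gamma^{-2}$, the terms of the second kind add up to
$O(\gamma|\log\gamma|)$. The function $x\mapsto\E[D_i(x)|\cF_j]$ is constant on
the blocks of level $i$ and has zero mean on those of level $i+1$. So the terms
of the first kind are orthogonal in $x$, and their squared norms add up to
$O(\gamma^2\log^2\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:tv} we can compute static expectations with $u=u^{(0)}$. The
correlations of \eqref{eq:spde} are translation invariant, so in part 1 we may
average over all translates of the two sites $x,y$. We do so without further
notation. The function $c(s)=\int f_sh_s\,\dd\nu$ is Lipschitz.

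\emph{Equal times.} The case $x=y$ is trivial. Otherwise choose $j$ with
$\ell_j\leqslant|x-y|<\ell_{j+1}$. By \eqref{eq:cov} and Lemma~\ref{l:heat}, and
since $u^{(j)}_x-u_y^{(j)}=O(\gamma)$,
\begin{equation}\label{eq:static}
\E[f(u_x)h(u_y)]=\E[f_{\tau_j}(u_x^{(j)})h_{\tau_j}(u^{(j)}_y)]+o(1)
=c\Big(\frac{\log^+|x-y|}{4\pi\beta}\Big)+o(1).
\end{equation}

\emph{Different times.} Put $2T=N^2|t-t'|$. Let $P_T$ be the semigroup of the
Dirichlet form $\mathcal E(R)=\beta^{-1}\int|\nabla R|^2\dd\mu$. The correlation
is the product in $L^2(\mu)$ of $P_Tf(u_x)$ and $P_Th(u_y)$. Let $j$ be the
largest index with $\ell_j^2\leqslant\max(1,T/\sqrt\beta)$, and let $\bar f_x$
be the average of $f(u)$ over the block of level $j$ containing $x$. We claim
that $P_Tf(u_x)-\bar f_x\to0$ in $L^2(\mu)$. First, by the spectral theorem,
\[
\|P_T\bar f_x-\bar f_x\|^2\leqslant2T\mathcal E(\bar f_x)\lesssim
\frac T{\beta\ell_j^2}\lesssim\beta^{-1/2}.
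\]
If $j=0$ this is the claim. Otherwise $T\geqslant1$. Let $R=f(u_x)-\bar f_x$,
so that $\mathcal E(P_{2T}R)\lesssim1/T$. The Bakry--\'Emery curvature
$\beta^{-1}\Ric+\operatorname{Hess}\mathscr H$ is bounded below uniformly in
$N$. The reverse local Poincar\'e inequality \cite[Theorem~4.7.2]{BGL} then
gives $\beta^{-1}|\nabla P_{2T}R|^2\lesssim\|R\|_\infty^2$ pointwise. By
\eqref{eq:poinc} and Theorem~\ref{th:tv},
\[
\E\Var(P_{2T}R\,|\,\cF_j)\lesssim\ell_j^2(T^{-1}+N^{-3})\to0 .
\]
Lemma~\ref{l:heat} gives $\E[R|\cF_j]\to0$. Hence
$\|P_TR\|^2=\int R\,P_{2T}R\,\dd\mu\to0$, and the claim follows.

The correlation is therefore $\E[\bar f_x\bar h_y]+o(1)$, an average of the
quantities \eqref{eq:static}. In this average the logarithm of the distance
differs from $\log\max(\ell_j,|x-y|)$ by $O(1)$ in mean. Also
$\log\ell_j=\log^+\sqrt{2T}+O(\log\beta)$. This proves part 1.

\emph{Fluctuations.} Let $k=k^{(n)}$ and $X=ko$. The first limit in part 2
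follows from \eqref{eq:poinc} and Lemma~\ref{l:heat} with $j=n$. For the second
one let $R=\avg_x\psi(x/N)f(u_x)$, fix a large $m$ and put $j=n-m$. By
\eqref{eq:poinc}, $R-\E[R|\cF_j]$ has size $\lesssim\gamma L^{-m}$ in $L^2$. By
Lemma~\ref{l:gauss},
\[
k^{(j)}=k\exp\big(\delta\gamma\varphi^{(j)}+O_m(\gamma^2)\big),\qquad
A^{(j)}=\gamma\nabla\varphi^{(j)}+O(\gamma^2).
\]
Expanding the function $F_x$ of Lemma~\ref{l:infl} at $(k,0)$ we find
\[
\E[R|\cF_j]=\avg_x\psi(x/N)\Big(F_x+\delta\gamma\,\partial_kF_x\,\varphi_x^{(j)}
+\gamma\,D_AF_x\nabla\varphi^{(j)}\Big)(k,0)+O_m(\gamma^2).
\]
The field $\varphi^{(j)}$ is independent of $k$. As $\varepsilon\to0$ its
covariance converges to that of the averages, over squares of side $L^{-m}$, of
the $\fm$--valued free field with metric $g(\tau)$.

The function $x\mapsto F_x(k,0)$ has period $\ell_j$, so the first term vanishes
when $L^m$ exceeds the degree of $\psi$. The third term has the form
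$\gamma\sum_ec_e\nabla\varphi^{(j)}(e)$ with $|c_e|\lesssim L^{-2m}$. Since
$K\geqslant1$, the limiting covariance of $\nabla\varphi^{(j)}$ is bounded on
$\ell^2$, and this term has size $\lesssim\gamma L^{-m}$. In the second term we
replace $\psi$ by its average on each block, at the cost
$O(\gamma\sqrt m\,L^{-m})$. By Lemma~\ref{l:heat} the average of $F_x(\cdot,0)$
over a block converges to $f_\tau(\cdot\,o)$ in $L^2(G)$. It is bounded in
$C^2$, so it converges in $C^1$. Recall that $\sqrt\beta\,\delta\gamma=1$.
Letting $\varepsilon\to0$ and then $m\to\infty$ gives
$\sqrt\beta R\to\dd f_\tau(X)\varphi(\psi)$ in law. The approximation uses the
same $k$ and $\varphi^{(j)}$ for all $f$ and $\psi$, so the convergence is
joint.
\end{proof}

\appendix

\section{Linear block decomposition}\label{s:linear}

We prove Lemma~\ref{l:linear} on $\Z^2$. The statements on tori follow by
periodisation. For a function $f$ and a one-form $a$ on $\R^2$ define
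\[
\sQ f(x)=\int_{x+[0,1]^2}f,\qquad
\sQ a(xy)=\int_0^1\int_{x+s(y-x)+[0,1]^2}a\cdot(y-x)\,\dd s .
\]
Then $\sQ\nabla=\nabla\sQ$, and $\sQ$ is a contraction from $L^2$ to $\ell^2$.

For a site field $\varphi$ let $\cI\varphi$ be the tensor product quadratic
spline with integer knots such that $\sQ\cI\varphi=\varphi$. For an edge field
$A$ let $\cI A$ be the one-form with $\sQ\cI A=A$ whose $i$-th component is a
linear spline in the $i$-th variable and a quadratic spline in the other one. In
the B-spline basis $\sQ$ has in both cases the symbol $\prod_i(2+\cos p_i)/3$,
which does not vanish. So $\cI$ is well defined and decays exponentially, and by
uniqueness $\cI\nabla=\nabla\cI$.

Let $V=\{f\in H^1(\R^2):\sQ f=0\}$. We first note that the orthogonal projection
on $\nabla V$ is bounded for the norm $\|w\,\cdot\,\|_{L^2}$ whenever
$|\nabla\log w|\leqslant c$, with $c$ small. It suffices to consider bounded
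$w$. If $\nabla f$ is the projection of $a$, test the equation with $w^2f$,
corrected by a multiple of a fixed bump function in each square so that it
belongs to $V$. Since $f$ has zero mean on each square, the Poincar\'e
inequality gives
\[
\|w\nabla f\|^2\leqslant C\|wa\|\,\|w\nabla f\|+Cc\,\|w\nabla f\|^2,
\]
which is the claim. The same argument on the lattice shows that $\Pi$ is bounded
on weighted $\ell^2$, uniformly in $L$, when $|\nabla\log w|\leqslant c/L$.

Let $\cU A=\cI A+\nabla f$, where $f\in V$ is chosen so that
$\cU A\perp\nabla V$. The kernel of $\cU$ decays exponentially in local $L^2$
norms. The divergence of $\cU A$ is constant on each square, and testing with a
bump function bounds it by the local norm of $\cU A$. Interior $W^{2,4}$
estimates for $f$ then give exponential decay in local $C^{1/2}$ norms. Let the
subscript $L$ denote the same objects for the lattice of blocks, so that
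$\cU_LA=L^{-1}(\cU A)(\cdot/L)$. We define
\[
K=\cU^*\cU,\qquad I=\sQ\,\cU_L .
\]

(i) and (ii). Since $\sQ\cU=1$ we have $K\geqslant1$. The operator $\cU$ maps a
constant edge field to the same constant form, and the integral of each
component of $\cU A$ is the sum of the corresponding component of $A$. So $K$ is
the identity on constants. Also $\langle\nabla\varphi,K\nabla\varphi\rangle$ is
the minimum of $\int|\nabla f|^2$ under the constraint $\sQ f=\varphi$, which
identifies the Gaussian field. The bounds on $I$ are the rescaled bounds on
$\cU$.

(iii). Write $\cU_LA=\cI_LA+\nabla f$ with $f\in V_L$. Coarse splines are fine
splines, so $\cI IA=\cI_LA+\nabla\cI\sQ f$. Hence $\cU_LA-\cI IA\in\nabla V$.
Moreover $\cU_LA$ is orthogonal to $\nabla V_L\supset\nabla V$. Therefore
$\cU I=\cU_L$. The $L^2$ norm of one-forms is scale invariant in two dimensions,
so $I^*KI=K$. For $\zeta\in\cZ$ we have $\cU\nabla\zeta\in\nabla V_L$, which
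gives the orthogonality. On $\cZ$ the operator $\nabla^*K\nabla$ is bounded
below by $cL^{-2}$ and has an analytic symbol with respect to the translations
by blocks. So its inverse decays exponentially.

(iv). We have $\cU_L\nabla\varphi=\nabla f$, where $f$ has block averages
$\varphi$. The field $\sQ f(x)-\varphi(x')$ belongs to $\cZ$, depends on
$\varphi$ through a decaying kernel and vanishes for constant $\varphi$. Writing
$\varphi(y')-\varphi(x')$ as a sum along a shortest path from $x'$ to $y'$, we
put it in the form $\Omega\nabla\varphi$, with $\Omega$ decaying and
$\cZ$--valued. Then $(I-I_0-\nabla\Omega)\nabla=0$. Each row of
$I-I_0-\nabla\Omega$ is thus a divergence free, exponentially decaying field on
$\Z^2$. Its stream function, normalised to vanish at infinity, decays
exponentially and defines the corresponding row of $\Theta$. Averaging over the
symmetries of the square makes $\Omega$ and $\Theta$ covariant.

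(v). The operator $\Pi I$ vanishes on constants. By the weighted bound on $\Pi$
and the Poincar\'e inequality, it is the gradient of a decaying $\cZ$--valued
operator, which we subtract from $\Omega$. By (iii), $\Pi KI=0$, so
\[
K^\circ-K=I^*(1-\Pi)(1-K)I .
\]
The operator $1-K$ annihilates constants, so by (ii) the kernel of $(1-K)I$ is
bounded by $CL^{-3/2}\exp(-c|e/L-e'|)$. In the weighted $\ell^2$ spaces this
operator has norm at most $CL^{-1/2}$, while $I^*$ and $1-\Pi$ are bounded
uniformly in $L$. Hence the kernel of $K^\circ-K$ is at most $CL^{-1/2}$ times a
decaying exponential. \qed

\end{document}
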